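\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\st}[1]{{\rm (#1)}\ \ }
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\L{\mathbb{L}}
\def\Ac{{\cal A}}
\def\Dc{{\cal D}}
\def\Ec{{\cal E}}
\def\Sc{{\cal S}}
\def\eps{\varepsilon}
\def\wt{\widetilde w}
\def\wb{\overline w}
\def\et{\widetilde\eta}
\def\Nb{\overline N}

\title{On the uniqueness of the ground state\\ of the random dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimum weight perfect matchings of $\Z^d$, $d\ge2$, for i.i.d.\ integrable weights with a density of bounded variation.
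We prove that the translation invariant ground state is unique in law, for every external field.
It follows that the optimal matching of a large torus converges locally, that the zero temperature surface tension is strictly convex, and that optimal domino tilings have a deterministic limit shape.
The proof rests on a monotonicity principle, derived from the Monge-Kantorovich duality and applied to two perturbations of the weights which preserve their law.
\end{abstract}

\section{Introduction}

The random dimer problem consists in putting independent random weights on the edges of a lattice, and looking for a perfect matching of minimal total weight.
It is a standard model of a disordered system at zero temperature, see e.g.\ Caracciolo et al.\ \cite{CFG}.
Two basic questions are whether the optimal matching of a large torus has a local limit in the sense of Aldous \& Steele \cite{AS}, and whether the optimal matching of a large domain has a limit shape.

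Both questions have been answered for related models.
On the complete bipartite graph, the local limit was identified by Aldous \cite{Aldous}, see also W\"astlund \cite{Wastlund}.
For uniformly distributed matchings, the limit shape is due to Cohn, Kenyon \& Propp \cite{CKP}, and the uniqueness of the ergodic Gibbs measure with given slope to Sheffield \cite{Sheffield}.
We also refer to \cite{CSW} for the limit shape in dimension three, and to \cite{KMT} for a variational principle for random surfaces in a random potential at positive temperature.
The uniqueness of the limit shape of uniform matchings comes from the strict concavity of the entropy, and there is no entropy term at zero temperature.

The closest earlier result is that of Krishnan \& Ray \cite{KR}, who proved the uniqueness of the ground state of the disordered \emph{monomer}-dimer model on $\Z^d$, see also Kang \& Liu \cite{KL} for Galton-Watson trees.
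They exclude infinite alternating paths by modifying the cost of leaving a vertex unmatched, an operation which has no counterpart for perfect matchings.
As far as we know, both of the above questions were open for perfect matchings of $\Z^d$.

In this paper, we show that the translation invariant ground state is unique in law for all $d\ge2$.
We deduce the existence of the local limit, the strict convexity of the surface tension and, in the plane, the limit shape.
The starting point is borrowed from the proof by Guo, Tan \& Touzi \cite{GTT} of the monotonicity principle of Beiglb\"ock, Cox \& Huesmann \cite{BCH} for optimal Skorokhod embeddings.
Along an optimizing sequence of the dual problem, the slack vanishes on the support of every optimizer, and comparing slacks before and after a modification constrains that support.
Here we modify the weights rather than the trajectories.
The resulting inequality is combined with fluctuation estimates in the spirit of Imry \& Ma \cite{IM} and Aizenman \& Wehr \cite{AW}.

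The results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}.

\section{Ground states of the random dimer model}\label{sec:main}

\subsection{Preliminaries}

Let $d\ge2$, and let $\L\subset\Z^d$ be the group of points with even coordinate sum.
The points of $\L$ are called black, and the other points white.
An edge is written $e=xy$, where $x$ is black and $y\sim x$ is white.
We denote by $e_1,\dots,e_d$ the canonical basis, and set $Q_L:=[-L,L)^d$ and $\Lambda_L:=Q_L\cap\L$.

The weights $w=(w_e)$ are i.i.d.\ with law $\nu$, and $\P$ denotes the product measure.
We assume throughout that
\begin{equation}\label{eq:ass}
\nu \mbox{ has a finite mean } \wb \mbox{ and a density of bounded variation on } \R .
\end{equation}
This covers the uniform, exponential and Gaussian laws.
The total variation of the density is denoted by $2K$.
A random field is called equivariant if it is a measurable function of $w$ which commutes with the translations of $\L$.

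A fractional matching is a function $p\ge0$ on the edges whose sum around each vertex equals $1$.
Perfect matchings are the fractional matchings with values in $\{0,1\}$.

\subsection{The stationary matching problem}

A \emph{plan} is a random fractional matching $p$, possibly using additional randomness, such that the law of $(w,p)$ is $\L$-invariant.
An equivariant plan is called a \emph{factor}.
The energy and the flux of a plan are
\[
\Ec(p):=\E\Big[\sum_{y\sim0}p_{0y}w_{0y}\Big]
\quad\mbox{and}\quad
s(p):=\E\Big[\sum_{y\sim0}p_{0y}\,y\Big]\in\Sc:=\{s\in\R^d:|s|_1\le1\}.
\]
For an external field $b\in\R^d$ and a flux $s\in\Sc$, we define
\begin{equation}\label{eq:P}
P(b):=\inf_p\big\{\Ec(p)-b\cdot s(p)\big\}
\quad\mbox{and}\quad
\sigma(s):=\inf\big\{\Ec(p):s(p)=s\big\}.
\end{equation}
The function $\sigma$ is the surface tension at zero temperature.

\begin{Remark}\label{rem:factor}
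This is a stationary transport problem, as in \cite{Aldous,HS}.
If $p$ is a plan, then $\E[p\,|\,w]$ is a factor with the same energy and flux.
Through their values at the origin, factors form a weak-$*$ compact convex subset of $L^\infty(\P)^{2d}$, on which $\Ec$ and $s$ are continuous.
Hence both infima are attained by factors, and $\sigma$ is convex and lower semicontinuous.
Every flux is achieved by a deterministic plan, so that $\sigma$ is bounded and $\sigma\le\wb$.
\end{Remark}

Set $c_{xy}:=w_{xy}-b\cdot(y-x)$, and let $\Dc$ be the set of all integrable equivariant fields $u=(u(v))_{v\in\Z^d}$ such that $u(x)+u(y)\le c_{xy}$ for every edge $xy$.
The dual problem is
\begin{equation}\label{eq:D}
D(b):=\sup_{u\in\Dc}\E\big[u(0)+u(e_1)\big].
\end{equation}

\subsection{Uniqueness and its consequences}

\begin{Definition}
A ground state with field $b$ is a $\{0,1\}$-valued plan which attains $P(b)$.
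\end{Definition}

\begin{Theorem}\label{th:unique}
Let $d\ge2$ and $b\in\R^d$, and assume \eqref{eq:ass}.

\noindent\st{i} Exactly one factor $p^b$ attains $P(b)$.
It takes values in $\{0,\frac12,1\}$, and $\{p^b=\frac12\}$ is either a.s.\ empty or a.s.\ a single bi-infinite path.

\noindent\st{ii} There is a ground state $M^b$ with field $b$, and the law of $(w,M^b)$ is unique.

\noindent\st{iii} The function $s\mapsto\sigma(s)-b\cdot s$ has a unique minimizer on $\Sc$.
In particular, $\sigma$ is strictly convex in the interior of $\Sc$.
\end{Theorem}

For $n\ge2$, identify the edges of the torus $(\Z/2n\Z)^d$ with the edges $xy$, $x\in\Lambda_n$, and let $M_n$ be its a.s.\ unique perfect matching of minimal weight.

\begin{Theorem}\label{th:torus}
For every finite set of edges $B$, the vector $(w_e,M_n(e))_{e\in B}$ converges in law to $(w_e,M^0(e))_{e\in B}$ as $n\to\infty$.
\end{Theorem}

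Now let $d=2$.
The height function $H$ of a fractional matching $p$ is defined on the faces of $\Z^2$, up to a constant, as follows: it increases by $2p_e-\frac12$ when $e$ is crossed with its black endpoint on the left.
We identify faces with their centres, and write $H_n\rightsquigarrow f$ if $n^{-1}H_n(n\,\cdot)\to f$ locally uniformly.

Let $O\subset\R^2$ be a bounded Lipschitz domain, and let $H^0_n$ be height functions of deterministic perfect matchings, with $H_n^0\rightsquigarrow f_0$.
Among the height functions of perfect matchings which agree with $H^0_n$ outside $nO$, let $H^*_n$ be the one of minimal weight.
Denote by $\Ac$ the set of Lipschitz functions $f$ on $\R^2$ such that $\nabla f\in\Sc$ a.e.\ and $f=f_0$ outside $O$.

\begin{Theorem}\label{th:shape}
The functional $\int_O\sigma(\nabla f)$ has a unique minimizer $f^*$ on $\Ac$, and $H_n^*\rightsquigarrow f^*$ in probability.
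\end{Theorem}

\begin{Remark}
\st{i} The condition $d\ge2$ is needed, as the two perfect matchings of $\Z$ are both ground states with field $0$.

\noindent\st{ii} We do not know whether the path in Theorem \ref{th:unique} (i) can occur.
Thus we do not prove that $M^b$ is a function of the weights, but only that it is determined by the weights and at most one fair coin.
\end{Remark}

\section{Proof of the main results}\label{sec:proof}

The field $b$ is fixed until Section \ref{sec:end}.

\subsection{A heuristic argument}

We first describe the idea informally.
An optimal factor is supported on the edges where a dual potential $\varphi$ has no slack, and its fractional edges form bi-infinite paths.
Along such a path, the increments of $\varphi$ are dictated by the weights.

Add a noise of size $\eps$ to the weights, and correct it so as to preserve their law.
The old optimizer is then optimal up to $O(\eps^2)$ per vertex.
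Hence the change $h$ of the potential follows, along each path, a random walk with steps $\eps$, up to an error $O(\eps^2)$ per step.
After $a^2/\eps^2$ steps, the walk has moved by $a$ and the error is $O(a^2)$.
On the other hand, $\varphi$ is a measurable function of the weights, so that $h$ takes nearly equal values at nearby points as $\eps\to0$.
For small $a$, these two facts are incompatible if distinct paths come close to each other.

If there is only one path, two distinct optimal factors would give it an orientation which can be guessed from the nearby weights.
One can then push about $L^{d/2}$ weights of $Q_L$ in the direction of the path, at the price of a normal fluctuation.
This changes the potential by $L^{d/2}\ge L$, whereas its fluctuations are $o(L)$.

\subsection{A monotonicity principle}

We call a \emph{coupling} any pair $(w,\wt)$ of random weight configurations which both have law $\P$.
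Since bounded uniformly continuous functions of finitely many weights are dense in $L^1(\P)$, every $F\in L^1(\P)$ has the following property: along any sequence of couplings,
\begin{equation}\label{eq:cont}
\wt_e-w_e\to0\mbox{ in probability for each }e
\quad\Longrightarrow\quad \E|F(\wt)-F(w)|\to0 .
\end{equation}

\begin{Lemma}\label{lem:dual}
\st{i} We have $P(b)=D(b)$.

\noindent\st{ii} There are an integrable equivariant field $\eta\ge0$ on the edges and a field $\varphi=\varphi(w,\cdot)$ on the vertices, with $\varphi(0)=0$, such that
\begin{equation}\label{eq:phi}
\varphi(x)-\varphi(y)=c_{xy}-\eta_{xy}\quad\mbox{for every edge }xy,
\end{equation}
and such that every optimal factor $p$ satisfies $p_e\eta_e=0$ a.s.\ for all $e$.

\noindent\st{iii} For a coupling $(w,\wt)$, set $h:=\varphi(\wt,\cdot)-\varphi(w,\cdot)$.
Then $\E[h(v)]=0$, and $\E|h(v)|=o(|v|)$ as $|v|\to\infty$, uniformly over all couplings.
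\end{Lemma}

\begin{proof}
\st{i} Consider the equivariant fields $p\ge0$ which sum to $1$ around each \emph{black} vertex. They form a weak-$*$ compact convex set.
For an integrable equivariant field $u$ on the white vertices, let
\[
J(p,u):=\E\Big[\sum_{y\sim0}p_{0y}\big(c_{0y}-u(y)\big)+u(e_1)\Big].
\]
By invariance, $\E\sum_yp_{0y}u(y)=\E[u(e_1)\sum_xp_{xe_1}]$.
Hence $\sup_uJ(p,u)$ equals $\Ec(p)-b\cdot s(p)$ if $p$ is a factor, and $+\infty$ otherwise.
The function $J$ is affine and continuous in each variable, so the minimax theorem \cite{Sion} gives $P(b)=\sup_u\min_pJ(p,u)$.
This is $D(b)$, as one sees by setting $u(x):=\min_{y\sim x}(c_{xy}-u(y))$ at the black vertices.

\st{ii} Let $(u^n)\subset\Dc$ be a maximizing sequence, and $\eta^n_{xy}:=c_{xy}-u^n(x)-u^n(y)\ge0$.
For every factor $p$,
\begin{equation}\label{eq:slack}
\E\Big[\sum_{y\sim0}p_{0y}\eta^n_{0y}\Big]\longrightarrow\Ec(p)-b\cdot s(p)-P(b).
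\end{equation}
The choice $p\equiv\frac1{2d}$ shows that $(\eta^n_{0y})_n$ is bounded in $L^1$.
By the theorem of Koml\'os \cite{Komlos}, the Ces\`aro means of a subsequence converge a.s.\ to an integrable limit $\eta\ge0$, which is equivariant.
If $p$ is optimal, then \eqref{eq:slack} and Fatou's lemma give $p_e\eta_e=0$.
Finally, the alternating sum of $c-\eta^n$ along any cycle vanishes.
The same is then true for $c-\eta$, which provides $\varphi$.

\st{iii} The first claim is clear.
The increments of $\varphi$ are equivariant and integrable, and each non-zero translation is ergodic under $\P$.
Applying the $L^1$ ergodic theorem along each vector of a basis of $\L$, we find a deterministic $a\in\R^d$ such that $\E|\varphi(v)-a\cdot v|=o(|v|)$.
The second claim follows by the triangle inequality.
\end{proof}

\begin{Lemma}\label{lem:paths}
Let $p$ be an optimal factor. Then $\Gamma:=\{e:0<p_e<1\}$ is a.s.\ a union of disjoint bi-infinite paths.
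\end{Lemma}

\begin{proof}
We have $\eta=0$ on $\Gamma$.
By \eqref{eq:phi}, the alternating sum of $w$ along a cycle of $\Gamma$ would vanish, which has probability zero.
Hence $\Gamma$ is a forest, and all its vertices have degree at least $2$.
A finite forest has fewer edges than vertices, so the sum of $\deg_\Gamma(v)-2$ over the vertices of $\Gamma$ in $Q_L$ is $O(L^{d-1})$.
Taking expectations and using invariance, we see that all degrees equal $2$.
\end{proof}

A coupling is called a \emph{rearrangement} on a finite set of edges $B$ if $\wt=w$ outside $B$, and $\wt|_B$ is a function of $w|_B$ and of independent randomness.
We write $\et:=\eta(\wt)$, while $p$, $\eta$ and $\Gamma$ are always evaluated at $w$.
By \eqref{eq:phi},
\begin{equation}\label{eq:h}
h(x)-h(y)=\wt_{e}-w_{e}-\et_{e}\quad\mbox{for every edge $e=xy$ with }\eta_e=0.
\end{equation}

\begin{Proposition}\label{prop:MP}
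Let $p$ be a factor such that $p_e\eta_e=0$ for all $e$. Then every rearrangement on $B$ satisfies
\begin{equation}\label{eq:MP}
\E\Big[\sum_{e}p_e\et_e\Big]\le\E\Big[\sum_{e\in B}p_e(\wt_e-w_e)\Big],
\end{equation}
where the first sum runs over all edges of $\Z^d$.
\end{Proposition}

\begin{proof}
Let $n$ be so large that $B\subset Q_n$.
Define $w^n$ by performing the given rearrangement on $B$, and independent copies of it on the other translates $B+z$, $z\in2n\Z^d$.
Then $(w,w^n)$ is a $2n\Z^d$-invariant coupling. Let $h^n$ be the corresponding difference of potentials, and
\[
S_L:=\sum_{x\in\Lambda_L}\sum_{y\sim x}\Big(p_{xy}-\frac1{2d}\Big)\big(h^n(x)-h^n(y)\big).
\]
Since $p-\frac1{2d}$ sums to zero around each vertex, the coefficient of $h^n(v)$ in $S_L$ vanishes unless $v$ is within distance $1$ of $\partial Q_L$.
Hence $\E[S_L]=o(L^d)$ by Lemma \ref{lem:dual} (iii).
By periodicity, $\E[S_L]=(L/n)^d\,\E[S_n]$ when $L$ is an odd multiple of $n$, and therefore $\E[S_n]=0$.
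As $h^n$ is centred, \eqref{eq:h} turns this identity into
\[
\E\Big[\sum_{x\in\Lambda_n}\sum_{y\sim x}p_{xy}\,\eta_{xy}(w^n)\Big]=\E\Big[\sum_{e\in B}p_e(\wt_e-w_e)\Big].
\]
Each weight of $w^n$ is eventually equal to that of $\wt$, so that $\eta_e(w^n)\to\et_e$ in $L^1$ by \eqref{eq:cont}.
The terms on the left are non-negative, and \eqref{eq:MP} follows by letting $n\to\infty$.
\end{proof}

\subsection{Technical results}

In this section, $\Gamma$ is the set of fractional edges of some optimal factor, and $p$ is obtained from that factor by giving the value $\frac12$ to all edges of $\Gamma$.
By Lemma \ref{lem:paths}, $p$ is a factor to which Proposition \ref{prop:MP} applies.

The first lemma says that independent noise is far from being a gradient on a graph with many cycles.

\begin{Lemma}\label{lem:gauss}
There is a constant $c_0>0$ with the following property.
Consider an oriented multigraph with $n\ge1$ vertices and $m\in[\frac32n,2n]$ edges $j=(j^-,j^+)$, and independent Gaussian variables $g_j$ with variances at least $1$. Then
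\[
\E\Big[\inf_{\psi\in\R^n}\sum_j|g_j-\nabla_j\psi|\Big]\ge c_0n,
\quad\mbox{where }\nabla_j\psi:=\psi(j^+)-\psi(j^-).
\]
\end{Lemma}

\begin{proof}
Let $2\delta:=40^{-4}$, and suppose that the sum is less than $\delta n/4$ for some $\psi$.
Then $|g_j-\nabla_j\psi|\le\delta$ on a set $J$ of at least $\frac54n$ edges.
After rounding $\psi$ down to $\delta\Z$, we have $|g_j-\nabla_j\psi|\le2\delta$ on $J$.

There are at most $4^n$ choices for $J$. Fix one, together with a spanning forest of it, and condition on the values of $g$ on this forest.
This leaves at most $5^n$ possibilities for the rounded gradient on the forest, and hence on $J$.
For each of them, the remaining edges of $J$, of which there are at least $n/4$, satisfy the inequality independently, each with probability at most $2\delta$.
The event under consideration thus has probability at most $20^n(2\delta)^{n/4}\le\frac12$, and we may take $c_0=\delta/8$.
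\end{proof}

\begin{Proposition}\label{prop:one}
Almost surely, $\Gamma$ contains at most one path.
\end{Proposition}

\begin{proof}
Suppose not. Then there is $z\in\L$ such that $0$ and $z$ lie on distinct paths with some probability $\alpha>0$.
We call $x\in\L$ a \emph{rung}, with endpoints $x$ and $x+z$, if these two vertices lie on distinct paths.

\st{i} Fix an integer $\ell\ge1$, and select each point of $\L$ independently with probability $1/(24\ell)$.
A selected rung is \emph{kept} if no other selected rung has an endpoint within $\ell$ steps, along $\Gamma$, of one of its endpoints.
At most $4(2\ell+1)\le12\ell$ other rungs are involved in this condition, so the kept rungs have density at least $\alpha/(48\ell)$ in $\L$.

A path which carries an endpoint of a kept rung carries infinitely many of them in both directions.
Indeed, let each vertex of such a path send a unit mass to the nearest such endpoint on the path, splitting it in case of a tie.
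By invariance, the mass received by a vertex has finite expectation.

These paths are therefore cut into finite \emph{segments} of more than $\ell$ edges.
Taking the kept rungs as vertices and the segments as edges, we obtain a $4$-regular multigraph.
Let $G_L$ consist of the $n_L$ kept rungs in $\Lambda_L$, and of the $m_L\le2n_L$ segments which join two of them and lie in $Q_L$.
The density of kept rungs adjacent to a segment longer than $R$ tends to $0$ as $R\to\infty$.
Hence, by the ergodic theorem,
\begin{equation}\label{eq:count}
\lim_{L\to\infty}\frac{n_L}{|\Lambda_L|}\ge\frac{\alpha}{48\ell}
\quad\mbox{and}\quad\lim_{L\to\infty}\frac{m_L}{n_L}=2,\quad\mbox{a.s.}
\end{equation}

\st{ii} Let $(\xi_e)$ be i.i.d.\ standard Gaussian variables, independent of $w$ and of the selection, and let $\eps>0$.
Let $T$ be the monotone map which sends the law of $w_e+\eps\xi_e$ to $\nu$.
We define a rearrangement on $B:=\{xy:x\in\Lambda_L\}$ by $\wt_e:=T(w_e+\eps\xi_e)$.
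The distribution function $F$ of $\nu$ satisfies $\int|F(t+a)+F(t-a)-2F(t)|\,dt\le2Ka^2$, so that
\[
\E|\wt_e-w_e-\eps\xi_e|=\int_\R\big|\E[F(t-\eps\xi_e)]-F(t)\big|\,dt\le K\eps^2 .
\]
Since $\E[p_e\xi_e]=0$, the right-hand side of \eqref{eq:MP} is at most $K\eps^2|B|$, and hence $\E\sum_{e\in\Gamma}\et_e\le2K\eps^2|B|$.
It follows from \eqref{eq:h} that, for $e=xy\in\Gamma\cap B$,
\begin{equation}\label{eq:walk}
h(x)-h(y)=\eps\xi_e+r_e,\quad\mbox{with}\quad
\E\Big[\sum_{e\in\Gamma\cap B}|r_e|\Big]\le3K\eps^2|B|=6dK\eps^2|\Lambda_L| .
\end{equation}
Moreover, by \eqref{eq:cont} applied to $\varphi(\cdot,z)$, there is a function $\omega$, independent of $L$ and $\ell$, such that $\omega(\eps)\to0$ as $\eps\to0$ and
\begin{equation}\label{eq:rung}
\E|h(x+z)-h(x)|\le\omega(\eps)\quad\mbox{for all }x\in\L .
\end{equation}

\st{iii} For a segment $j$ of $G_L$, oriented from the rung $j^-$ to the rung $j^+$, let $g_j:=\sum_{e\in j}\pm\xi_e$, with the sign $+$ on the edges traversed from white to black.
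Given $w$ and the selection, the $g_j$ are independent Gaussian variables with variances at least $\ell$.
We sum \eqref{eq:walk} along each segment.
As two segments end at $x+z$ for each kept rung $x$, we get
\[
\sum_j\big|\eps g_j-\big(h(j^+)-h(j^-)\big)\big|
\le\sum_{e\in\Gamma\cap B}|r_e|+2\sum_{x\in\Lambda_L\ {\rm selected}}|h(x+z)-h(x)| .
\]
Take expectations and divide by $|\Lambda_L|$.
On the left, we use Lemma \ref{lem:gauss} conditionally, together with \eqref{eq:count}.
On the right, we use \eqref{eq:walk}, \eqref{eq:rung}, and the independence of the selection and $h$.
Letting $L\to\infty$ yields
\[
c_0\,\eps\sqrt\ell\;\frac{\alpha}{48\ell}\le6dK\eps^2+\frac{\omega(\eps)}{12\ell}.
\]
Now take $\eps=a/\sqrt\ell$, multiply by $\ell$ and let $\ell\to\infty$.
We obtain $c_0\alpha a/48\le6dKa^2$ for all $a>0$, which is a contradiction.
\end{proof}

An \emph{orientation} of $\Gamma$ is an equivariant field $\tau$ on the edges which vanishes outside $\Gamma$ and alternates between $1$ and $-1$ along it.

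\begin{Proposition}\label{prop:orient}
If $\Gamma$ is a.s.\ a single path, then it has no orientation.
\end{Proposition}

\begin{proof}
Let $\tau$ be an orientation, and order $\Gamma$ so that the edges with $\tau_e=1$ go from white to black.
By \eqref{eq:h}, whenever $v$ precedes $v'$ on $\Gamma$,
\begin{equation}\label{eq:along}
h(v')-h(v)=\sum_{e\in\Gamma[v,v']}\tau_e\,(\wt_e-w_e-\et_e).
\end{equation}

\st{i} Set $\kappa:=10^{-6}$, and choose an edge $e^0$ with $\P[\tau_{e^0}=1]>0$.
The density of $\nu$ is a.s.\ positive and continuous at $w_{e^0}$.
By martingale convergence along dyadic partitions, there is an event $A$ of positive probability, which requires each weight of a finite set $C\ni e^0$ to lie in a given interval, such that
\[
\P[\tau_{e^0}\ne1\,|\,A]\le\kappa
\quad\mbox{and}\quad
\nu(\,\cdot\,|\,I)\ge\tfrac12\,{\rm Unif}(I),
\]
where $I$ is the interval prescribed for $w_{e^0}$.
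Using independent randomness, we can then declare $e^0$ \emph{active} on a part of $A$ of conditional probability $\frac12$, on which $w_{e^0}$ is uniform in $I$ and independent of the other weights.
Given that $e^0$ is active, $\tau_{e^0}\neq1$ has probability at most $2\kappa$.

Fix $R\ge1$ such that the translates of $C$ by $2R\Z^d$ are disjoint, and do this independently for all those contained in $Q_L$.
The number $N$ of active edges is binomial, and its mean $\Nb$ is of order $L^d$.

\st{ii} To each active edge we attach the bit $0$ or $1$, according to whether its weight lies in the lower or the upper half of $I$.
Flipping a bit means shifting the weight by $\pm t$, where $t:=|I|/2$.
Let $Z$ be the number of bits equal to $1$.
Draw a fresh variable $Z'$ with law ${\rm Bin}(N,\frac12)$, and set $k:=|Z'-Z|$.
If $Z'>Z$, flip $k$ uniformly chosen zeros. Otherwise, flip $k$ uniformly chosen ones.

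Condition on the active set, on the other weights, and on the position of each active weight within its half of $I$.
The old bits are then i.i.d.\ and fair. So are the new ones, since they are exchangeable with a binomial sum.
We have thus defined a rearrangement $\wt$, in which $k$ weights move by $t$ in a common direction.
Note that $\E[k^2]=\Nb/2$ and that, by the central limit theorem,
\begin{equation}\label{eq:clt}
\P\big[k\ge\tfrac12\Nb^{1/2}\big]\ge0.4\quad\mbox{for large }L.
\end{equation}

\st{iii} Among the vertices of $\Gamma$ in $Q_L$, call the first $\lfloor\kappa\Nb\rfloor$ \emph{initial} and the last $\lfloor\kappa\Nb\rfloor$ \emph{final}.
An active edge is \emph{bad} if $\tau_e\ne1$, or if it has an initial or final endpoint.
The number $N_0$ of bad edges satisfies $\E[N_0]\le4\kappa\Nb$.

Let $k_0$ be the number of flipped bad edges.
Outside an event of exponentially small probability, both $Z$ and $N-Z$ exceed $\Nb/4$.
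The conditional mean of $k_0$, given $w$, the active set and $Z'$, is then at most $k\min(1,4N_0/\Nb)$.
By the Cauchy-Schwarz inequality, $\E[k_0]\le3(\kappa\Nb)^{1/2}$ for large $L$.
Since $\E[\wt_e-w_e]=0$ and $p=\frac12$ on $\Gamma$, Proposition \ref{prop:MP} gives
\[
\E\Big[\sum_{e\in\Gamma}\et_e\Big]\le2\,\E\Big[\sum_e\big(p_e-\tfrac12\big)(\wt_e-w_e)\Big]\le t\,\E[k_0].
\]
By Markov's inequality, $2tk_0+\sum_{e\in\Gamma}\et_e$ exceeds $\frac t4\Nb^{1/2}$ with probability at most $36\sqrt\kappa<0.1$.
Together with \eqref{eq:clt}, this shows that, with probability at least $0.3$,
\begin{equation}\label{eq:gain}
t(k-2k_0)-\sum_{e\in\Gamma}\et_e\ \ge\ \tfrac t4\Nb^{1/2}\ \ge\ 3\delta L .
\end{equation}
Here $\delta>0$ does not depend on $L$, because $d\ge2$.

\st{iv} On the event \eqref{eq:gain}, some active edge is not bad.
There are then $\lfloor\kappa\Nb\rfloor$ initial vertices, as many final vertices, and all active edges which are not bad lie between the two groups.
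By \eqref{eq:along} and \eqref{eq:gain}, $|h(v')-h(v)|\ge3\delta L$ for every initial $v$ and every final $v'$.
Hence $|h|>\delta L$ on the whole of one of the two groups.
However, by Lemma \ref{lem:dual} (iii), the expected number of vertices of $Q_L$ with $|h|>\delta L$ is $o(L^d)$.
This is a contradiction for large $L$.
\end{proof}

\subsection{Proof of Theorems \ref{th:unique}, \ref{th:torus} and \ref{th:shape}}\label{sec:end}

\noindent{\bf Proof of Theorem \ref{th:unique}.}
\st{i} Let $p^1,p^2$ be optimal factors, and let $\Gamma$ be the set of fractional edges of their average, which is also optimal.
By Proposition \ref{prop:one} and ergodicity, $\Gamma$ is either a.s.\ empty or a.s.\ a single path.
The field $p^1-p^2$ vanishes outside $\Gamma$ and alternates between two opposite values along it.
If it were non-zero with positive probability, hence a.s., its sign would be an orientation.
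By Proposition \ref{prop:orient}, we conclude that $p^1=p^2=:p^b$.
The same argument, applied to $(p^b-\frac12){\bf 1}_\Gamma$, shows that $p^b=\frac12$ on $\Gamma$.

\st{ii} If $M$ is a ground state, then $\E[M\,|\,w]=p^b$ by Remark \ref{rem:factor}.
Thus $M=p^b$ outside $\Gamma$ and, given $w$, the two perfect matchings of $\Gamma$ are equally likely.
Conversely, this conditional law defines a ground state.

\st{iii} Any minimizer is the flux of an optimal factor, and so equals $s(p^b)$.
Strict convexity follows, since $\sigma$ has a subgradient at each interior point of $\Sc$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{th:torus}.}
Any subsequential limit in law of $(w,M_n)$ is a $\{0,1\}$-valued plan.
By uniform integrability, its energy is the limit of the expected weight of $M_n$ per black vertex.
In view of Theorem \ref{th:unique} (ii), it suffices to show that the upper limit of this quantity is at most $P(0)$.

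Let $q:=p^0-\frac1{2d}$. By uniqueness and symmetry, $\E[q_e]=0$.
Fix $\delta\in(0,1)$ and a smooth function $\chi$ with values in $[0,1-\delta]$ and compact support in $(-1,1)^d$. On the torus, set
\[
\pi_{xy}:=\frac1{2d}+\chi(x/n)\,q_{xy}\ \ge\ \frac{\delta}{2d}.
\]
The sum of $\pi$ around a vertex $v$ is $1+g(v)$, where $g=0$ at the black vertices, $\sum_vg(v)=0$, and at the white vertices
\[
n\,g(y)=\nabla\chi(y/n)\cdot\sum_{x\sim y}(x-y)\,q_{xy}+O(1/n).
\]
Divide $Q_n$ into $k^d$ nearly equal boxes, and let $\bar g$ be equal on each box to the average of $g$.
We have $\|g\|_\infty=O(1/n)$ and, by the ergodic theorem, $\|\bar g\|_\infty=o(1/n)$ a.s.\ for fixed $k$.

On a box with sides at most $\ell$, a function with zero sum which is bounded by $a$ is the divergence of a flow bounded by $2\ell a$.
To see this, average it in each coordinate direction in turn, and integrate the successive differences along lines.
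Applying this to $g-\bar g$ in each box and to $\bar g$ in $Q_n$, we find a flow $j$ with divergence $g$ and $\|j\|_\infty\le O(1/k)+o(1)$.
Read $j_{xy}$ from black to white, and take $k$ and $n$ so large that $\|j\|_\infty\le\delta/(2d)$.
Then $\pi+j$ is a fractional matching of the torus.
By Birkhoff's theorem it is a mixture of perfect matchings, so its weight is at least that of $M_n$.

By the ergodic theorem, the weight of $M_n$ per black vertex therefore has a.s.\ upper limit at most
$\wb+\bar\chi\,(P(0)-\wb)+\delta\,\E|w_e|$, where $\bar\chi$ is the average of $\chi$ on $(-1,1)^d$.
The same holds for its expectation, by uniform integrability.
We conclude by letting $\delta\to0$ and $\bar\chi\to1$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{th:shape}.}
\st{i} We first recall some standard facts, see e.g.\ \cite{CKP}.
Let $\rho(v,v')$ be half the length of the shortest path of faces from $v$ to $v'$ which crosses each edge with the black endpoint on its left.
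These paths alternate between horizontal and vertical steps of arbitrary signs, so $\rho(v,v')=|v-v'|_\infty+O(1)$.
A function $H$ is the height function of a fractional matching if and only if $H(v)-H(v')\le\rho(v,v')$ for all $v,v'$.

Given two height functions $G,H$ and a finite set of faces $U$, let
\[
H^+(v):=\inf_{v'\notin U}\big\{H(v')+\rho(v,v')\big\},\qquad
H^-(v):=\sup_{v'\notin U}\big\{H(v')-\rho(v',v)\big\}.
\]
Then $(G\vee H^-)\wedge H^+$ is a height function equal to $H$ outside $U$. We say that it is obtained by gluing $G$ into $H$ on $U$.
Further, let $H=H^0_n$ outside $nO$, and let $\theta$ be uniform on $[0,1)$.
Then $H^0_n+2\lfloor\frac12(H-H^0_n)+\theta\rfloor$ is the height function of a perfect matching, with the same boundary values and with mean $H$.
So $H^*_n$ is optimal among fractional competitors as well.

For $V\subset\R^2$, write $W_n(H,V):=2n^{-2}\sum_{x\in nV\cap\L}\sum_yp_{xy}w_{xy}$, where $p$ corresponds to $H$.
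By the law of large numbers, boundary layers of small area contribute little to $W_n$, uniformly in $H$.
If $H_n\rightsquigarrow f$ and $V$ is a square, then summing increments gives
\begin{equation}\label{eq:flux}
2n^{-2}\sum_{x\in nV\cap\L}\ \sum_{y\sim x}p_{xy}(y-x)\longrightarrow\int_V(\partial_2f,-\partial_1f).
\end{equation}
Note that $\sigma$ is invariant under rotation by a right angle.
Finally, $\sigma=\wb$ on $\partial\Sc$.
Indeed, a factor with flux $(a,1-a)$, $a\in[0,1]$, only uses the directions $e_1$ and $e_2$.
Then $p_{x,x+e_1}$ is invariant under translation by $e_1-e_2$, so the factor is deterministic. The other sides are symmetric.

\st{ii} We claim that a.s., for any height functions with $H_n\rightsquigarrow f$ along a subsequence,
\begin{equation}\label{eq:lower}
\liminf W_n(H_n,O)\ge\int_O\sigma(\nabla f).
\end{equation}
Let $V$ be a dyadic square, $b\in\mathbb{Q}^2$, and let $u$ belong to a fixed maximizing sequence for $D(b)$.
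Multiply $c_{xy}\ge u(x)+u(y)$ by $p_{xy}$ and sum over $x\in nV\cap\L$ and $y\sim x$.
The ergodic theorem, \eqref{eq:flux} and Lemma \ref{lem:dual} (i) give
$\liminf W_n(H_n,V)\ge|V|\,(P(b)+b\cdot s_V)$, where $s_V$ is the average of $(\partial_2f,-\partial_1f)$ on $V$.
The supremum over $b$ is $|V|\sigma(s_V)$, because $\sigma$ is convex and lower semicontinuous.
We now fill $O$ with small dyadic squares, and obtain \eqref{eq:lower} from Lebesgue's differentiation theorem and Fatou's lemma.

\st{iii} We next show that, for $f\in\Ac$ and $\eps>0$, with probability tending to $1$,
\begin{equation}\label{eq:upper}
W_n(H^*_n,O)\le\int_O\sigma(\nabla f)+C\eps,
\end{equation}
where $C$ denotes constants depending only on $O$ and $\nu$.
The height function $v\mapsto\inf_{v'}\{nf(v'/n)+\rho(v,v')\}$ is at bounded distance from $nf(\cdot/n)$.
Gluing it into $H^0_n$ on $nO$ gives a deterministic competitor $H_n\rightsquigarrow f$.
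By the weak law of large numbers, $W_n(H_n,V)\to\wb\,|V|$ in probability, for $V=O$ and for every square $V$.

Let $z\in O$ be a point of differentiability of $f$ and a Lebesgue point of $\sigma(\nabla f)$, with $|\nabla f(z)|_1<1$.
Take a factor of minimal energy with flux $(\partial_2f(z),-\partial_1f(z))$.
By the ergodic theorem and \eqref{eq:flux}, its height function $G_n$, with a suitable additive constant, converges after rescaling to the tangent plane of $f$ at $z$.
Glue $G_n$ into $H_n$ on $nV$, where $V\subset O$ is the closed square with centre $z$ and side $r$.
On $V$, the tangent plane is within $o(r)$ of $f$, and its slope is interior to $\Sc$.
Hence, for small $r$ and large $n$, we have $H_n^-<G_n<H_n^+$ at all faces of $nV$ at distance more than $\eps rn$ from its boundary.
The glued function thus has weight at most $\int_V\sigma(\nabla f)+C\eps|V|$ on $V$, with probability tending to $1$.

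By Vitali's covering theorem, finitely many disjoint squares of this kind cover $O\cap\{|\nabla f|_1<1\}$ up to a set of area $\eps$.
We perform the gluing in each of them. Since $\sigma=\wb$ on $\partial\Sc$, this proves \eqref{eq:upper}.

\st{iv} By \eqref{eq:lower}, \eqref{eq:upper} and the Arzel\`a-Ascoli theorem, each subsequence has a further subsequence along which, a.s., all limit points of the rescaled $H^*_n$ are minimizers on $\Ac$.
It remains to show that the minimizer is unique.

Let $s$ lie in an open side of $\Sc$.
As $\sigma$ is constant on that side, a supporting plane at $s$ would touch the graph of $\sigma$ along the whole side, contradicting Theorem \ref{th:unique} (iii).
So $\sigma$ has no subgradient at $s$, and its derivative at $s$ in the direction of the interior point $0$ is $-\infty$, see \cite[Theorem 23.3]{Rock}.

Suppose that $f_1\ne f_2$ are minimizers. Then $f:=\frac12(f_1+f_2)$ is one too, and $\sigma$ is affine on $[\nabla f_1,\nabla f_2]$ a.e.
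By Theorem \ref{th:unique} (iii), $\nabla f$ lies in an open side of $\Sc$ a.e.\ on $X:=\{\nabla f_1\ne\nabla f_2\}$.
The set $X$ has positive area, and is contained in $\{f_1\neq f_2\}$ up to a null set.
Choose a density point $z$ of $X$ with $f_1(z)\ne f_2(z)$, and let $g\in\Ac$ be the pointwise median of $f_1$, $f_2$ and the constant $f(z)$.
Then $\nabla g=0$ near $z$. As $t\downarrow0$, the quotients
\[
t^{-1}\big(\sigma((1-t)\nabla f+t\nabla g)-\sigma(\nabla f)\big)
\]
are bounded above by convexity, and tend to $-\infty$ a.e.\ on the part of $X$ near $z$.
Their integral is therefore negative for small $t$, which contradicts the minimality of $f$.
\qed

\begin{Remark}
\st{i} The use of the slacks $\eta^n$ in Lemma \ref{lem:dual} is modelled on \cite{GTT}.
There, the estimate on the slack is localized by conditioning at a stopping time.
In Proposition \ref{prop:MP}, it is localized by repeating one rearrangement with a large period.

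\noindent\st{ii} Proposition \ref{prop:one} is an analogue of the theorem of Newman \& Stein \cite{NS} that two ground states drawn from a metastate of the planar spin glass differ by at most one domain wall, and the word ``rung'' is theirs.
They argue by planarity and local changes of the couplings, whereas the continuity \eqref{eq:cont} of the dual potential is available in all dimensions.
Proposition \ref{prop:orient} is a version of the comparison between volume fluctuations and boundary effects in \cite{AW}.
It is not restricted to $d=2$ because, for a single path, the boundary effect reduces to two values of the potential.
\end{Remark}

\end{document}
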